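\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{mainapp}[mainthm]{Application}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\calH}{\mathscr{H}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\res}{\,\llcorner\,}
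\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[Second-order limits of nonlocal perimeters]{Bending energies as second-order limits of nonlocal perimeters in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the gap between the perimeter and a nonlocal perimeter whose kernel concentrates at a scale $\eps$. This gap is the energy of a screened liquid drop of large mass at the critical coupling. In the plane and for the Yukawa kernel, Muratov, Novaga and Simon showed that, after division by $\eps^2$, it gives rise to the elastica energy. We treat \textsl{every dimension $n\geq3$} and a general class of even, possibly anisotropic, kernels with finite third moment.
Assuming nothing but a bound on the rescaled gap, we prove that the boundaries subconverge to an \textsl{integral varifold with square-integrable second fundamental form}, and we establish the sharp lower bound for the energy, multiplicities included.
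It follows that the rescaled gap $\Gamma$-converges, at every set with compact $C^2$ boundary, to an explicit bending energy, which for radial kernels is a multiple of $\int (H^2+2|A|^2)$.
Finally, we deduce the second-order $\Gamma$-limit, at smooth functions, in the Bourgain--Brezis--Mironescu formula for the total variation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a nonnegative even kernel on $\R^n$ with finite first moment. For $\eps>0$ we consider the nonlocal perimeter
\[
\Per_\eps(E)\coloneqq\iint_{E\times E^c}K_\eps(x-y)\dd x\dd y,\qquad K_\eps(z)\coloneqq\eps^{-n-1}K(z/\eps),
\]
and its local counterpart
\[
P_\varphi(E)\coloneqq\int_{\partial^*E}\varphi(\nu_E)\dd\calH^{n-1},\qquad \varphi(\nu)\coloneqq\frac12\int_{\R^n}K(z)|z\cdot\nu|\dd z .
\]
It is classical that $\Per_\eps\leq P_\varphi$, and that $\Per_\eps$ converges to $P_\varphi$ as $\eps\to0$ (see \cite{BBM,Dav,Pon}). Our subject is the next term in this expansion, that is, the behavior of
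\begin{equation}\label{eq:F}\tag{$\star$}
\calF_\eps(E)\coloneqq\frac{P_\varphi(E)-\Per_\eps(E)}{\eps^2}
\end{equation}
as $\eps\to0$. We set $\calF_\eps(E)=+\infty$ if $E$ does not have finite perimeter.

On a fixed smooth set, a Taylor expansion shows that $\calF_\eps(E)$ tends to the integral over $\partial E$ of a quadratic form in the curvatures. The problem is to decide whether this expansion has a variational meaning. Sets depending on $\eps$ may be rough at scale $\eps$, fold onto themselves or change topology, and they might lower the energy in this way. That they do not was proved in \cite{MNS} for $n=2$ and the Yukawa kernel. To our knowledge, the literature contains no such result for $n\geq3$. An $L^2$ bound on the curvature makes a planar curve $C^{1,\frac12}$, but such a bound is critical for surfaces in $\R^3$ and supercritical when $n\geq4$. In general there is then no parametrization of the boundaries to work with.

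\subsection*{Reformulation of the liquid drop problem}

The functional \eqref{eq:F} governs Gamow's model with a screened repulsion. Suppose that $K$ is radial and integrable, and normalized so that $\varphi\equiv1$ on $\bbS^{n-1}$. Let $\gamma>0$, and write a set of mass $m$ as $\eps^{-1}E$ with $|E|=|B_1|$. Following Pegon \cite{Peg}, we subtract the bulk part of the repulsion and obtain
\[
P(\eps^{-1}E)+\gamma\iint_{\eps^{-1}E\times\eps^{-1}E}K(x-y)\dd x\dd y
=\gamma m\|K\|_{L^1}+\eps^{1-n}\big(P(E)-\gamma\Per_\eps(E)\big).
\]
Large masses correspond to small $\eps$, and the effective surface tension is $1-\gamma$. It vanishes at $\gamma=1$. In the critical window $\gamma=1-\sigma\eps^2$ we have
\begin{equation}\label{eq:window}
\eps^{-2}\big(P(E)-\gamma\Per_\eps(E)\big)=(1-\sigma\eps^2)\calF_\eps(E)+\sigma P(E),
\end{equation}
so that $\calF_\eps$ becomes part of the leading shape-dependent term.

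\subsection*{General assumptions and results}

Throughout the paper, $n\geq3$ and $K:\R^n\setminus\{0\}\to[0,+\infty)$ is a Borel function such that:
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $K$ is even, and its restriction to each sphere centered at the origin is continuous;
\item\label{H2} $K(z)\leq\bar k(|z|)$ for some function $\bar k$ with $\int_0^\infty\bar k(r)(r^n+r^{n+2})\dd r<\infty$;
\item\label{H3} $\int_0^\infty K(r\theta)\dd r>0$ for every $\theta\in\bbS^{n-1}$.
\end{enumerate}
Every nontrivial radial kernel with finite first and third moments is admissible. We require neither monotonicity, nor integrability at the origin.

For $\nu\in\bbS^{n-1}$ and a symmetric matrix $A$ with $A\nu=0$, we define
\begin{equation}\label{eq:Q}
Q_\nu(A)\coloneqq\frac1{24}\int_{\nu^\perp}K(z)(Az\cdot z)^2\dd\calH^{n-1}(z).
\end{equation}
If $E$ is an open set with compact $C^2$ boundary and second fundamental form $A_E$, we let
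\[
\calW(E)\coloneqq\int_{\partial E}Q_{\nu_E}(A_E)\dd\calH^{n-1}.
\]
When $K(z)=k(|z|)$, the usual formula for the fourth moments of the sphere gives, with $H=\tr A$,
\begin{equation}\label{eq:Qrad}
Q_\nu(A)=c_K\big(H^2+2|A|^2\big),\qquad c_K\coloneqq\frac{|\bbS^{n-2}|}{24(n^2-1)}\int_0^\infty k(r)r^{n+2}\dd r .
\end{equation}

Our first result describes arbitrary sequences of bounded energy. We denote by $V_E$ the oriented varifold carried by $\partial^*E$. The terminology is recalled in Definition~\ref{dfn:var}.

\begin{mainthm}[Consequence of Propositions~\ref{prp:area}, \ref{prp:curv} and Theorems~\ref{thm:int}, \ref{thm:lower}]\label{main:cpt}
Let $\eps_j\to0$, and let $(E_j)$ satisfy $\Lambda\coloneqq\liminf_j\calF_{\eps_j}(E_j)<\infty$. Then, along a subsequence, $E_j$ converges in $L^1_\loc$ to a set $E$ of locally finite perimeter, and $V_{E_j}$ converges to an integral oriented varifold $V$ which bounds $E$. Moreover, $V$ has a second fundamental form $A\in L^2(V)$, and
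\begin{equation}\label{eq:lower}
\int Q_\nu\big(A(x,\nu)\big)\dd V(x,\nu)\leq\Lambda .
\end{equation}
\end{mainthm}

No bound on the perimeter, the volume or the diameter of $E_j$ is assumed. The varifold $V$ may contain sheets which are invisible in $E$, and \eqref{eq:lower} accounts for them with the optimal constant (see Remark~\ref{rmk:sheets}). At smooth sets, this identifies the $\Gamma$-limit.

\begin{mainthm}[See Section~\ref{subsec:gamma} and Appendix~\ref{app:smooth}]\label{main:gamma}
Let $E$ be an open set with compact $C^2$ boundary. Then:
\begin{enumerate}[label=(\roman*)]
\item $\liminf_j\calF_{\eps_j}(E_j)\geq\calW(E)$ whenever $\eps_j\to0$ and $E_j\to E$ in $L^1_\loc$;
\item $\calF_\eps(E)\to\calW(E)$ as $\eps\to0$.
\end{enumerate}
\end{mainthm}

There is a version for functions. For $u\in \mathrm{BV}(\R^n)$, let
\[
\calF_\eps(u)\coloneqq\frac1{\eps^2}\left(\int_{\R^n}\varphi(Du)-\frac12\iint_{\R^n\times\R^n}K_\eps(x-y)|u(x)-u(y)|\dd x\dd y\right)
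\]
be the rescaled error in the Bourgain--Brezis--Mironescu formula for the total variation, and let $\calF_\eps(u)=+\infty$ for other functions.

\begin{mainthm}[See Section~\ref{subsec:gamma}]\label{main:bv}
At every $u\in C_c^\infty(\R^n)$, the functionals $\calF_\eps$ $\Gamma$-converge, in $L^1$ and in $L^1_\loc$, to
\[
\int_{\{\nabla u\neq0\}}\frac{Q_\nu(\Pi\,D^2u\,\Pi)}{|\nabla u|}\dd x\in[0,+\infty],\qquad\text{where }\nu=\frac{\nabla u}{|\nabla u|},\quad\Pi=I-\nu\otimes\nu .
\]
\end{mainthm}

For the liquid drop model, these results read as follows.

\begin{mainapp}\label{main:app}
Let $K$ be radial with $\varphi\equiv1$ on $\bbS^{n-1}$, and let $\sigma\geq0$. Consider the energies \eqref{eq:window} under the constraint $|E|=|B_1|$. Sequences of bounded energy enjoy the compactness of Theorem~\ref{main:cpt}. At every open set $E$ of volume $|B_1|$ with compact $C^2$ boundary, the energies $\Gamma$-converge to
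\[
\sigma P(E)+c_K\int_{\partial E}\big(H^2+2|A_E|^2\big)\dd\calH^{n-1}.
\]
For the Yukawa kernel $K(z)=e^{-|z|}/(2\pi|z|)$ in $\R^3$, this is the Helfrich-type energy
\[
\sigma P(E)+\frac38\int_{\partial E}H^2\dd\calH^2-\pi\chi(\partial E),
\]
where $\chi$ is the Euler characteristic.
\end{mainapp}

The proofs start from a formula which writes $\eps^2\calF_\eps(E)$ as the integral over $\partial^*E$ of a density $\delta(x)$. This density measures the distance, at scale $\eps$, between $E$ and its tangent half-space at $x$. A formula of this kind is used in the plane in \cite{MNS}. We never show that $\partial^*E$ is close to a graph. We rely instead on the following three facts.
\begin{enumerate}[label=(\roman*)]
\item On $\partial^*E$, a mollification of $\ind_E$ at scale $\eps$ differs from its value for the half-space by $O(\sqrt\delta)$. Stokes' theorem, applied to nonlinear functions of such mollifications, then gives the identities of a curvature varifold with errors of order $\eps$.
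\item Cutting $\partial^*E$ along the level sets of a mollified normal produces integral currents with bounded boundary mass, among which no cancellation occurs. Integrality of the limit then follows from the Federer--Fleming theorem, in any dimension.
\item The rescaled height of the boundary over its tangent plane has a weak limit. The same identities force this limit to be $\frac12Az\cdot z$ plus a constant, and the singularity of the weight in $\delta$ forces the constant to vanish.
\end{enumerate}

Let us point out what is not proved here. At a nonsmooth set $E$, Theorem~\ref{main:cpt} bounds the $\Gamma$-lower limit from below by the least energy of an integral varifold which bounds $E$. Theorem~\ref{main:gamma} bounds the $\Gamma$-upper limit from above by the $L^1_\loc$ relaxation of $\calW$. We do not determine the $\Gamma$-limit at sets where these two bounds differ.

\subsection*{Outline of the paper}

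Section~\ref{sec:context} reviews earlier work. In Section~\ref{sec:prelim} we derive the boundary formula for $\calF_\eps$, introduce the mollified normal, and recall the notions we need on varifolds. Section~\ref{sec:cpt} contains the compactness part of Theorem~\ref{main:cpt}: area bounds, existence of the curvature, and integrality. In Section~\ref{sec:lower} we prove the lower bound \eqref{eq:lower} and deduce the remaining results. The expansion on a fixed smooth set is carried out in Appendix~\ref{app:smooth}.

\subsection*{Notation}

\paragraph{\textsl{Vectors and matrices.}}
For $\nu\in\bbS^{n-1}$, we let $\nu^\perp$ be the orthogonal hyperplane, $\Pi=I-\nu\otimes\nu$ the projection onto it, and $\mathbb H_\nu=\{z:z\cdot\nu<0\}$. The vectors
\[
\tau^{ik}(\nu)\coloneqq\nu_ie_k-\nu_ke_i,\qquad1\leq i,k\leq n,
\]
belong to $\nu^\perp$ and span it. We write $\partial_\tau=\tau\cdot\nabla$ and $\langle f,g\rangle=\int_{\R^n}fg\dd z$.

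\medskip
\paragraph{\textsl{Sets of finite perimeter.}}
We write $P(E)$ for the perimeter, $\partial^*E$ for the reduced boundary, $\nu_E$ for the outer normal, and $\mu_E=\calH^{n-1}\res\partial^*E$, so that $D\ind_E=-\nu_E\mu_E$ (see \cite{Mag}). If $\partial E$ is $C^2$, then $A_E$ is the tangential derivative of $\nu_E$, extended by $A_E\nu_E=0$.

\medskip
\paragraph{\textsl{Constants.}}
The letter $C$ and the symbol $O(\cdot)$ involve constants which may depend on $n$, on $K$ and on fixed test functions or compact sets, but never on $\eps$ or on the set.

\section{Motivation and context}\label{sec:context}

\subsection{Positive surface tension: the subcritical liquid drop}

For $\gamma<1$, the energy $P-\gamma\Per_\eps$ is comparable to the perimeter. Pegon \cite{Peg} showed that it has minimizers for small $\eps$ and that they converge to the ball. Under some further assumptions on the kernel, he also showed that large balls are unstable when $\gamma>1$. That subcritical minimizers of large mass are exactly balls was proved, for suitable kernels, in \cite{MP} in the plane and in \cite{GMP} in all dimensions. Recent existence results can be found in \cite{BDT,CDR}. The coercivity $P-\gamma\Per_\eps\geq(1-\gamma)P$, which is available in that regime, is lost at $\gamma=1$. Proposition~\ref{prp:area} will replace it.

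\subsection{Slow decay at infinity: nonlocal limits}

Second-order $\Gamma$-limits are known for several families of kernels with heavy tails. We mention the work of Muratov and Simon on dipolar repulsion in the plane \cite{MS}, that of Cesaroni and Novaga on the fractional perimeter as $s\to1$ \cite{CN}, and that of Kn\"upfer and Shi \cite{KS}. In these results the limit is again a nonlocal functional. Under \ref{H2}, on the contrary, the whole energy localizes on the boundary.

\subsection{Fast decay: the elastica in the plane}

The closest earlier result is due to Muratov, Novaga and Simon \cite{MNS}. They consider the critical window for the Yukawa kernel in $\R^2$. They prove $\Gamma$-convergence to a combination of the perimeter and of a relaxed elastica energy, and show that minimizers of the limit are disks or annuli. Theorems~\ref{main:cpt} and \ref{main:gamma} give the compactness, the lower bound and the limit at smooth sets in all higher dimensions, and for general kernels.

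\subsection{Other approximations of curvature energies}

The expansion of the covariogram of a fixed smooth body in $\R^3$, in which the combination $H^2+2|A|^2$ appears, goes back to Kirste and Porod \cite{KP}. See also \cite{AMM} for the heat content. Theorem~\ref{main:gamma}(ii) is an expansion of this classical type. For functions, Chambolle, Novaga and Pagliari \cite{CNP} computed a second-order $\Gamma$-limit for nonlocal energies with a strongly convex integrand. This excludes the total variation, which is the case of Theorem~\ref{main:bv}. The form of our statements, with a lower bound on integral varifolds and $\Gamma$-convergence at $C^2$ sets, is the one used by R\"oger and Sch\"atzle \cite{RS} for the diffuse-interface Willmore energy in dimensions two and three.

\section{Preliminaries}\label{sec:prelim}

\subsection{The energy as a boundary integral}

We introduce the weight
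\[
w(z)\coloneqq\int_1^\infty K(sz)s^{n-1}\dd s=|z|^{-n}\int_{|z|}^\infty K\Big(s\frac z{|z|}\Big)s^{n-1}\dd s,
\]
and the set $\calO\coloneqq\{w>0\}\cup\{0\}$.

\begin{lem}\label{lem:w}
The function $w$ is even and continuous on $\R^n\setminus\{0\}$. There are $r_0,c_0>0$ such that
\begin{equation}\label{eq:wsing}
w(z)\geq c_0|z|^{-n}\qquad\text{for }0<|z|<r_0 .
\end{equation}
The set $\calO$ is open and star-shaped with respect to the origin, and $1/w$ is bounded on compact subsets of $\calO$. We have $w(z)\leq\bar w(|z|)$ for some $\bar w$ with $\int_0^\infty\bar w(r)(r^n+r^{n+2})\dd r<\infty$, and
\begin{equation}\label{eq:wmom}
\varphi(\nu)=\int_{\mathbb H_\nu}w(z)|z\cdot\nu|\dd z,\qquad
Q_\nu(A)=\frac18\int_{\nu^\perp}w(z)(Az\cdot z)^2\dd\calH^{n-1}(z).
\end{equation}
\end{lem}

\begin{proof}
By \ref{H1}, \ref{H2} and dominated convergence, the function $m(r,\theta)\coloneqq r^nw(r\theta)$ is continuous on $(0,\infty)\times\bbS^{n-1}$. It is nonincreasing in $r$. By \ref{H3}, the open sets $\{\theta:m(r,\theta)>0\}$ cover the sphere as $r\downarrow0$, so one of them is the whole sphere. This gives \eqref{eq:wsing} and the assertions on $\calO$. Fubini's theorem gives
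\[
\int_0^\infty w(r\theta)r^{n+p-1}\dd r=\frac1p\int_0^\infty K(r\theta)r^{n+p-1}\dd r\qquad(p>0).
\]
The cases $p=1$ and $p=3$ yield \eqref{eq:wmom}. Applied to $\bar k$ in place of $K$, they also yield the majorant $\bar w$.
\end{proof}

Let $E$ have finite perimeter and let $\eps>0$. For $x\in\partial^*E$ and $\nu=\nu_E(x)$, we set
\begin{equation}\label{eq:eta}
\eta_x(z)\coloneqq\ind_{\mathbb H_\nu}(z)-\ind_E(x+\eps z),\qquad
\delta(x)\coloneqq\int_{\R^n}w(z)|z\cdot\nu|\,|\eta_x(z)|\dd z .
\end{equation}
Observe that
\begin{equation}\label{eq:sign}
\eta_x(z)\in\{0,-\sgn(z\cdot\nu)\}\qquad\text{whenever }z\cdot\nu\neq0 .
\end{equation}

\begin{prp}\label{prp:rep}
For every set $E$ of finite perimeter,
\[
\eps^2\calF_\eps(E)=\int\delta\dd\mu_E .
\]
\end{prp}

\begin{proof}
Neither side changes when $E$ is replaced by $E^c$, so we may assume $|E|<\infty$. The covariogram $g(h)\coloneqq|E\cap(E+h)|$ is Lipschitz, and for almost every $h$,
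\[
\nabla g(h)=-\int\ind_E(x-h)\nu_E(x)\dd\mu_E(x).
\]
Integrating $\nabla g$ along almost every ray, and then setting $z=th$, we find
\begin{align*}
\Per_\eps(E)&=\frac1\eps\int_{\R^n}K(h)\big(g(0)-g(\eps h)\big)\dd h
=-\int_{\R^n}\int_0^1K(h)\,h\cdot\nabla g(\eps th)\dd t\dd h\\
&=-\int_{\R^n}w(z)\,z\cdot\nabla g(\eps z)\dd z
=\int\int_{\R^n}w(z)\big(-z\cdot\nu_E(x)\big)\ind_E(x+\eps z)\dd z\dd\mu_E(x).
\end{align*}
The last step uses that $w$ is even. All integrals converge absolutely, since $|z|w(z)$ is integrable. By \eqref{eq:wmom}, $P_\varphi(E)$ is given by the last expression with $\ind_E(x+\eps z)$ replaced by $\ind_{\mathbb H_{\nu_E(x)}}(z)$. We subtract and use \eqref{eq:sign}.
\end{proof}

\begin{lem}\label{lem:basic}
Let $L\subset\calO$ be compact. For every $x\in\partial^*E$, with $\nu=\nu_E(x)$,
\[
\int_L|z\cdot\nu|\,|\eta_x|\dd z\leq C\delta(x),\qquad\int_L|\eta_x|\dd z\leq C\sqrt{\delta(x)} .
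\]
\end{lem}

\begin{proof}
The first inequality holds because $1/w$ is bounded on $L$. For $t>0$, split $L$ according to whether $|z\cdot\nu|\leq t$ or not. This gives $\int_L|\eta_x|\leq C(t+\delta(x)/t)$, and we optimize in $t$.
\end{proof}

\subsection{Mollifications and the approximate normal}

For $\rho\in C_c^\infty(\calO)$, we define
\[
u_\rho(x)\coloneqq\int_{\R^n}\rho(z)\ind_E(x+\eps z)\dd z,\qquad G_\rho(p)\coloneqq\int_{\{z\cdot p<0\}}\rho(z)\dd z\quad(p\neq0).
\]
The function $u_\rho$ is smooth and bounded on $\R^n$, and $\eps\,\partial_lu_\rho=-u_{\partial_l\rho}$. The function $G_\rho$ is smooth and $0$-homogeneous, with
\begin{equation}\label{eq:gradG}
\nabla G_\rho(\nu)=-\int_{\nu^\perp}\rho(z)z\dd\calH^{n-1}(z)\qquad(\nu\in\bbS^{n-1}).
\end{equation}
If $x\in\partial^*E$, $\nu=\nu_E(x)$ and $\tau\in\nu^\perp$, then
\begin{equation}\label{eq:urho}
u_\rho(x)=G_\rho(\nu)-\langle\rho,\eta_x\rangle,\qquad\eps\,\partial_\tau u_\rho(x)=\langle\partial_\tau\rho,\eta_x\rangle .
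\end{equation}
The second identity follows from the first one applied to $\partial_\tau\rho$, whose integral over $\mathbb H_\nu$ is zero.

Fix once and for all a function $\rho_0(z)=\beta(|z|^2)$, with $\beta$ smooth, which is compactly supported in $B_{r_0}$ and has integral $1$ on hyperplanes through the origin. The \textsl{approximate normal} is the smooth vector field
\[
N\coloneqq-\eps\nabla u_{\rho_0}.
\]
On $\partial^*E$ we define the symmetric matrix $A_\eps\coloneqq\Pi\,DN\,\Pi$, where $\Pi$ projects onto $\nu_E^\perp$.

\begin{lem}\label{lem:N}
At every $x\in\partial^*E$, with $\nu=\nu_E(x)$, we have
\begin{equation}\label{eq:N}
|N-\nu|\leq C\sqrt\delta,\qquad|DN|\leq C\frac{\sqrt\delta}\eps,\qquad|DN\tau-A_\eps\tau|\leq C\frac\delta\eps|\tau|\quad\text{for }\tau\in\nu^\perp .
\end{equation}
In particular, $\int|DN|^2\dd\mu_E\leq C\calF_\eps(E)$.
\end{lem}

\begin{proof}
By the divergence theorem, $\int_{\mathbb H_\nu}\nabla\rho_0=\nu$. By evenness, $\int_{\mathbb H_\nu}D^2\rho_0=\frac12\int_{\R^n}D^2\rho_0=0$. Hence \eqref{eq:urho} gives
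\[
N(x)=\nu-\langle\nabla\rho_0,\eta_x\rangle,\qquad\eps DN(x)=\langle D^2\rho_0,\eta_x\rangle,
\]
and the first two estimates follow from Lemma~\ref{lem:basic}. For $\tau\in\nu^\perp$ we have $DN\tau-A_\eps\tau=(DN\tau\cdot\nu)\nu$ and
\[
D^2\rho_0(z)\tau\cdot\nu=4\beta''(|z|^2)(z\cdot\tau)(z\cdot\nu).
\]
Because of the factor $z\cdot\nu$, the first inequality of Lemma~\ref{lem:basic} applies and gives the third estimate. The last assertion follows from Proposition~\ref{prp:rep}.
\end{proof}

We will differentiate along $\partial^*E$ only through the following form of Stokes' theorem. If $f\in C^1(\R^n)$ is bounded and has bounded gradient, then
\begin{equation}\label{eq:stokes}
\int\tau^{ik}(\nu_E)\cdot\nabla f\dd\mu_E=0\qquad\text{for all }i,k .
\end{equation}
For $f\in C_c^\infty(\R^n)$, this is the Gauss--Green formula for the divergence-free field $(\partial_kf)e_i-(\partial_if)e_k$. The general case follows by approximation, since $\mu_E$ is finite.

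\subsection{Oriented varifolds}

\begin{dfn}\label{dfn:var}
An \textsl{oriented varifold} is a Radon measure $V$ on $\R^n\times\bbS^{n-1}$. Its projection on $\R^n$ is denoted by $\|V\|$, and convergence is tested against $C_c(\R^n\times\bbS^{n-1})$. For a set $E$ of locally finite perimeter, $V_E$ is the image of $\mu_E$ under $x\mapsto(x,\nu_E(x))$.
\begin{enumerate}[label=(\roman*)]
\item $V$ \textsl{bounds} $E$ if $\int\zeta(x)\nu\dd V=\int\zeta\nu_E\dd\mu_E$ for all $\zeta\in C_c(\R^n)$.
\item $V$ is \textsl{integral} if there are a countably $(n-1)$-rectifiable set $M$, a Borel unit normal $\mathbf n$ to $M$, and functions $\theta^\pm:M\to\{0,1,2,\dots\}$ such that, for all $\psi\in C_c(\R^n\times\bbS^{n-1})$,
\[
\int\psi\dd V=\int_M\big(\theta^+\psi(x,\mathbf n)+\theta^-\psi(x,-\mathbf n)\big)\dd\calH^{n-1}.
\]
\item A field $A\in L^1_\loc(V)$ of symmetric matrices with $A(x,\nu)\nu=0$ is a \textsl{second fundamental form} of $V$ if, for all $\psi=\psi(x,p)\in C_c^1(\R^n\times\R^n)$ and all $i,k$,
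\begin{equation}\label{eq:hutch}
\int\big(\nabla_x\psi(x,\nu)+A(x,\nu)\nabla_p\psi(x,\nu)\big)\cdot\tau^{ik}(\nu)\dd V(x,\nu)=0 .
\end{equation}
\end{enumerate}
\end{dfn}

Condition (iii) is an oriented form of Hutchinson's definition \cite{Hut}. Indeed, replacing $\psi$ by $p_i\psi$ in \eqref{eq:hutch} and summing over $i$ gives the familiar identity
\[
\int\big(\Pi\nabla_x\psi+A\nabla_p\psi-(\tr A)\psi\,\nu\big)\dd V=0 .
\]
We will need that $A$ is determined locally; compare \cite{Man}. In the present setting, this follows from the argument that shows that the gradient of a Sobolev function vanishes on its level sets.

\begin{lem}\label{lem:local}
Let $A$ be a second fundamental form of $V$, and let $\mathbf m\in C^1(\R^n;\R^n)$. For $V$-almost every $(x,\nu)$ such that $\nu=\mathbf m(x)$, we have $A(x,\nu)\tau=D\mathbf m(x)\tau$ for all $\tau\in\nu^\perp$.
\end{lem}

\begin{proof}
Choose $b\in C_c^\infty(\R)$ with $b'(0)=1$, and let $b_\lambda(s)\coloneqq\lambda b(s/\lambda)$. As $\lambda\to0$, we have $b_\lambda\to0$ uniformly, and $b_\lambda'\to\ind_{\{0\}}$ pointwise and boundedly. Fix an index $l$, apply \eqref{eq:hutch} to $\psi=\zeta(x,p)\,b_\lambda(p_l-\mathbf m_l(x))$ with $\zeta\in C_c^1(\R^n\times\R^n)$, and let $\lambda\to0$. We obtain
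\[
\int_{\{\nu_l=\mathbf m_l(x)\}}\zeta\,(Ae_l-\nabla\mathbf m_l)\cdot\tau^{ik}(\nu)\dd V=0 .
\]
Since $\zeta$, $l$, $i$ and $k$ are arbitrary and $A$ is symmetric, the lemma follows.
\end{proof}

\section{Compactness of sequences with bounded energy}\label{sec:cpt}

\subsection{Area bounds}

The following estimate is a nonlocal version of the bound on area ratios by the Willmore energy, and we use a test field of the same kind as in \cite{Sim2}. It fails in the plane, as large disks show.

\begin{prp}\label{prp:area}
For every set $E$ of finite perimeter, every $x_0\in\R^n$ and every $r\geq\eps$,
\[
\mu_E(B_r(x_0))\leq Cr^2\calF_\eps(E).
\]
\end{prp}

\begin{proof}
We may assume $x_0=0$. Let $q\coloneqq r^2+|x|^2$ and $X\coloneqq x/q$, so that $|X|\leq1/r$ and $|DX|\leq3/q$. Apply \eqref{eq:stokes} to $f=X_kN_i$ and sum over $i$ and $k$. With $\nu=\nu_E$, this gives
\[
\int\Big((\nu\cdot N)\dvg X-\nu\cdot DX\,N+\nu\cdot DN\,X-(X\cdot\nu)\dvg N\Big)\dd\mu_E=0 .
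\]
By \eqref{eq:N}, the sum of the first two terms is $\tr(\Pi\,DX)+O(\sqrt\delta/q)$. The sum of the last two terms is
\[
\nu\cdot DN\,\Pi X-(X\cdot\nu)\tr A_\eps=O\Big(\frac\delta{r\eps}+\frac{|x\cdot\nu|}q\frac{\sqrt\delta}\eps\Big).
\]
Since $n\geq3$,
\[
\tr(\Pi\,DX)=\frac{(n-1)r^2+(n-3)|x|^2+2(x\cdot\nu)^2}{q^2}\geq2\,\frac{r^2+(x\cdot\nu)^2}{q^2}.
\]
Using $r\geq\eps$, we deduce that
\[
2\int\frac{r^2+(x\cdot\nu)^2}{q^2}\dd\mu_E\leq C\int\Big(\frac{r+|x\cdot\nu|}q\,\frac{\sqrt\delta}\eps+\frac\delta{\eps^2}\Big)\dd\mu_E .
\]
The left-hand side is finite. Young's inequality and Proposition~\ref{prp:rep} thus give $\int r^2q^{-2}\dd\mu_E\leq C\calF_\eps(E)$. It remains to note that $r^2q^{-2}\geq1/(4r^2)$ on $B_r$.
\end{proof}

\subsection{Curvature of the limit}\label{subsec:curv}

From now on, and until the end of Section~\ref{subsec:ident}, we consider $\eps_j$ and $E_j$ as in Theorem~\ref{main:cpt}. We pass to subsequences without relabeling, and first arrange that $\calF_{\eps_j}(E_j)\to\Lambda$. We write $\mu_j$, $\nu_j$, $V_j$, $\eta_{j,x}$, $\delta_j$, $N_j$, $A_j$ for the objects associated with $E_j$ and $\eps_j$. Functions on $\partial^*E_j$ are also viewed as functions defined $V_j$-almost everywhere.

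By Proposition~\ref{prp:area}, the measures $\mu_j$ are locally uniformly bounded. We may therefore assume that $E_j\to E$ in $L^1_\loc$, where $E$ has locally finite perimeter, and that $V_j\to V$. Passing to the limit in $D\ind_{E_j}=-\nu_j\mu_j$ shows that $V$ bounds $E$. Proposition~\ref{prp:rep} and the Cauchy--Schwarz inequality give, for every $R>0$,
\begin{equation}\label{eq:errors}
\int_{B_R}\Big(\sqrt{\delta_j}+\frac{\delta_j}{\eps_j}\Big)\dd\mu_j\longrightarrow0,\qquad\sup_j\int_{B_R}\frac{\sqrt{\delta_j}}{\eps_j}\dd\mu_j<\infty .
\end{equation}

By Lemma~\ref{lem:N}, the integrals $\int|A_j|^2\dd V_j$ are bounded. Thus we may assume that the matrix-valued measures $A_jV_j$ converge. Their limit is bounded on continuous, compactly supported test functions by a multiple of the $L^2(V)$ norm. Hence it has the form $AV$ with $A\in L^2(V)$. Symmetry and the relation $A\nu=0$ pass to the limit.

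\begin{prp}\label{prp:curv}
The field $A$ is a second fundamental form of $V$.
\end{prp}

\begin{proof}
By density, it suffices to prove \eqref{eq:hutch} for $\psi\in C_c^2(B_R\times\R^n)$, where $R$ is arbitrary. Let $f(x)\coloneqq\psi(x,N_j(x))$ and $\tau=\tau^{ik}(\nu_j)$. On $\partial^*E_j\cap B_R$, the estimates \eqref{eq:N} give
\begin{align*}
\partial_\tau f&=\nabla_x\psi(x,N_j)\cdot\tau+\nabla_p\psi(x,N_j)\cdot DN_j\tau\\
&=\big(\nabla_x\psi(x,\nu_j)+A_j\nabla_p\psi(x,\nu_j)\big)\cdot\tau+O\Big(\sqrt{\delta_j}+\frac{\delta_j}{\eps_j}\Big).
\end{align*}
The left-hand side has zero integral against $\mu_j$ by \eqref{eq:stokes}. We conclude with \eqref{eq:errors}.
\end{proof}

\subsection{Integrality of the limit}

We use two standard results on integer multiplicity rectifiable currents in an open set $U$ (see \cite[\S27 and \S28]{Sim1}).
\begin{enumerate}[label=(\alph*)]
\item \textsl{Closure theorem.} A weak limit of such currents whose masses and boundary masses are bounded in $U$ is again such a current.
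\item \textsl{Slicing.} If $T$ is such a current with $\partial T=0$, and $f$ is smooth, then
\[
\int_\R\mathbf M_U\big(\partial(T\res\{f>t\})\big)\dd t\leq\int_U|\nabla f|\dd\|T\| .
\]
\end{enumerate}
Through the Hodge star, we identify an $(n-1)$-current of locally finite mass with an $\R^n$-valued measure. Integer multiplicity rectifiable currents then correspond to the measures $\theta\,\mathbf n\,\calH^{n-1}\res M$, where $M$ is rectifiable, $\mathbf n$ is a unit normal to $M$, and $\theta$ takes integer values. Using currents to keep track of the Gauss map is in the spirit of \cite{AST}. Here we only use its level sets, so we need no bound on the minors of $DN_j$.

\begin{thm}\label{thm:int}
The varifold $V$ is integral.
\end{thm}

\begin{proof}
Disintegrate $V=\|V\|\otimes V_x$, where the $V_x$ are probability measures on $\bbS^{n-1}$. For $e\in\bbS^{n-1}$ and $t\in(\frac12,1)$, consider the open cap $D=D_{e,t}\coloneqq\{\nu\in\bbS^{n-1}:\nu\cdot e>t\}$ and the vector measure
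\[
\lambda_D\coloneqq\Big(\int_D\nu\dd V_x(\nu)\Big)\|V\| .
\]

\textit{Step 1.} We claim that, for every $e$ and almost every $t$, $\lambda_{D_{e,t}}$ is an integer multiplicity rectifiable current. It suffices to prove this in each ball $B_R$, $R\in\mathbb N$. Let
\[
T_{j,t}\coloneqq\ind_{\{e\cdot N_j>t\}}\,\nu_j\,\mu_j .
\]
These are integer multiplicity rectifiable currents with bounded mass in $B_R$. The current $\nu_j\mu_j$ has no boundary. Hence (b), \eqref{eq:N} and \eqref{eq:errors} give
\[
\sup_j\int_{1/2}^1\mathbf M_{B_R}(\partial T_{j,t})\dd t\leq\sup_j\int_{B_R}|DN_j|\dd\mu_j<\infty .
\]
By Fatou's lemma, almost every $t$ satisfies $\liminf_j\mathbf M_{B_R}(\partial T_{j,t})<\infty$. All but countably many $t$ satisfy $V(\R^n\times\partial D_{e,t})=0$. Fix $t$ with both properties.

For $s>0$, the indicators of $\{e\cdot N_j>t\}$ and $\{e\cdot\nu_j>t\}$ differ only where $|N_j-\nu_j|>s$ or $|e\cdot\nu_j-t|\leq s$. In $B_R$, the $\mu_j$-measure of the first set tends to zero by \eqref{eq:N} and \eqref{eq:errors}. The upper limit of the measure of the second set is at most $V(\overline{B_R}\times\{|e\cdot\nu-t|\leq s\})$, which tends to zero with $s$. It follows that $T_{j,t}$ converges to $\lambda_{D_{e,t}}$ in $B_R$. The claim follows from (a), applied to a subsequence along which the boundary masses are bounded.

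\textit{Step 2.} By Step 1, we can choose a countable family $\mathscr D$ of such caps with the following two properties. Each $\lambda_D$, $D\in\mathscr D$, is an integer multiplicity rectifiable current, carried by a set $M_D$. Each point of $\bbS^{n-1}$ lies in caps of $\mathscr D$ of arbitrarily small diameter.

Since $t>\frac12$, we have
\begin{equation}\label{eq:nocancel}
\Big|\int_D\nu\dd V_x\Big|\geq\frac12V_x(D)\qquad\text{for all }D\in\mathscr D .
\end{equation}
Finitely many caps $D_1,\dots,D_J\in\mathscr D$ cover the sphere, so $\|V\|\leq2\sum_l|\lambda_{D_l}|$. Consequently $\|V\|=\theta\,\calH^{n-1}\res M$, where $M\coloneqq\bigcup_{D\in\mathscr D}M_D$ is rectifiable and $\theta\geq0$ is real-valued. Let $\mathbf n$ be a unit normal to $M$. The approximate tangent planes of $M$ and $M_D$ agree almost everywhere on $M_D$. Hence, for $\|V\|$-almost every $x$, we have $\theta(x)>0$ and
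\begin{equation}\label{eq:integer}
\theta(x)\int_D\nu\dd V_x\in\mathbb Z\,\mathbf n(x)\qquad\text{for all }D\in\mathscr D .
\end{equation}

Fix such an $x$, and let $\nu_0$ belong to the support of $V_x$. Take caps of $\mathscr D$ which contain $\nu_0$ and shrink to it. The averages of $\nu$ over these caps with respect to $V_x$ are parallel to $\mathbf n(x)$ by \eqref{eq:integer}, and they converge to $\nu_0$. Therefore $V_x$ is concentrated on $\{\pm\mathbf n(x)\}$. No cap of $\mathscr D$ contains two antipodal points. Applying \eqref{eq:integer} to a cap containing $\mathbf n(x)$, and then to a cap containing $-\mathbf n(x)$, shows that $\theta^\pm(x)\coloneqq\theta(x)V_x(\{\pm\mathbf n(x)\})$ are integers.
\end{proof}

\section{The sharp lower bound and \texorpdfstring{$\Gamma$}{Gamma}-convergence}\label{sec:lower}

\subsection{The limit height function}

We keep the setting of Section~\ref{subsec:curv}. If $\partial E_j$ were a graph over its tangent plane at $x$, then $\eta_{j,x}/\eps_j$, integrated in the normal direction, would be its rescaled depth below this plane. We pass to the limit in this quantity without assuming any such structure.

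Let $Y\coloneqq\R^n\times\bbS^{n-1}\times\calO$. For $a\in C_c(Y)$, we define
\[
\ell_j(a)\coloneqq\frac1{\eps_j}\int\big\langle a(x,\nu_j(x),\cdot),\eta_{j,x}\big\rangle\dd\mu_j(x).
\]
By Lemma~\ref{lem:basic} and \eqref{eq:errors}, the $\ell_j$ are signed Radon measures on $Y$ with locally bounded total variation. We may thus assume that $\ell_j(a)\to\ell(a)$ for all $a\in C_c(Y)$. We also introduce the Radon measure $\mathfrak m$ on $Y$ given by
\[
\int a\dd\mathfrak m\coloneqq\int\int_{\nu^\perp\cap\calO}a(x,\nu,z)\dd\calH^{n-1}(z)\dd V(x,\nu).
\]

\begin{prp}\label{prp:height}
There is a function $h\in L^1_\loc(\mathfrak m)$ such that
\begin{equation}\label{eq:height}
\ell(a)=\int ah\dd\mathfrak m\quad\text{for all }a\in C_c(Y),\qquad\text{and}\qquad\frac12\int wh^2\dd\mathfrak m\leq\Lambda .
\end{equation}
\end{prp}

\begin{proof}
Let $a\in C_c(Y)$, extended by zero for $z\notin\calO$. By \eqref{eq:sign}, for $x\in\partial^*E_j$, $\nu=\nu_j(x)$ and $z\cdot\nu\neq0$,
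\[
\frac{a\,\eta_{j,x}}{\eps_j}-\frac{w\,|z\cdot\nu|\,|\eta_{j,x}|}{\eps_j^2}\leq\frac1{\eps_j^2}\Big(-\eps_j\,a\sgn(z\cdot\nu)-w\,|z\cdot\nu|\Big)_+ .
\]
We integrate in $z=y+\eps_js\nu$, with $y\in\nu^\perp$ and $s\in\R$, and then against $\mu_j$. By Proposition~\ref{prp:rep}, this gives
\begin{equation}\label{eq:dual}
\ell_j(a)-\calF_{\eps_j}(E_j)\leq\int I_j\dd V_j,
\end{equation}
where
\[
I_j(x,\nu)\coloneqq\int_{\nu^\perp}\int_\R\Big(-a(x,\nu,y+\eps_js\nu)\sgn s-w(y+\eps_js\nu)|s|\Big)_+\dd s\dd\calH^{n-1}(y).
\]
The integrand is bounded by $\sup|a|$. It vanishes unless $x$ and $y$ lie in fixed bounded sets and $|s|\leq\sup(|a|/w)<\infty$.

Let $(x_j',\nu_j')\to(x,\nu)$, and choose rotations tending to the identity which map $\nu$ to $\nu_j'$. Since $a$ and $w$ are continuous for $z\neq0$, dominated convergence gives
\[
I_j(x_j',\nu_j')\longrightarrow\int_{\nu^\perp}\int_\R\big(-a\sgn s-w|s|\big)_+\dd s\dd\calH^{n-1}
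=\int_{\nu^\perp\cap\calO}\frac{a^2}{2w}\dd\calH^{n-1}.
\]
Here only one sign of $s$ contributes. As the sequence $(x_j',\nu_j')$ is arbitrary, $I_j$ converges uniformly to a continuous, compactly supported function. Passing to the limit in \eqref{eq:dual}, we obtain
\[
\ell(a)\leq\Lambda+\frac12\int\frac{a^2}w\dd\mathfrak m .
\]
Replacing $a$ by its real multiples yields $\ell(a)^2\leq2\Lambda\int a^2w^{-1}\dd\mathfrak m$. The Riesz representation theorem in $L^2(w^{-1}\mathfrak m)$ now gives \eqref{eq:height}. The function $h$ is locally integrable because $1/w$ is locally bounded.
\end{proof}

\subsection{Identification of the height}\label{subsec:ident}

\begin{thm}\label{thm:lower}
For $\mathfrak m$-almost every $(x,\nu,z)$, we have
\[
h(x,\nu,z)=\frac12A(x,\nu)z\cdot z .
\]
As a consequence, \eqref{eq:lower} holds.
\end{thm}

\begin{proof}
\textit{Step 1.} Fix $\rho\in C_c^\infty(\calO)$ and $\psi\in C_c^2(B_R\times\R^n)$. Let $\widetilde G\in C_c^\infty(\R^n)$ agree with $G_\rho$ near $\bbS^{n-1}$, and let $u_j$ be the function $u_\rho$ associated with $E_j$ and $\eps_j$. We apply \eqref{eq:stokes} to
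\[
f(x)\coloneqq\psi\big(x,N_j(x)\big)\,v_j(x),\qquad v_j\coloneqq u_j-\widetilde G(N_j).
\]
On $\partial^*E_j$, let $\tau=\tau^{ik}(\nu_j)$. By \eqref{eq:urho}, Lemma~\ref{lem:basic} and \eqref{eq:N}, we have
\[
v_j=O\big(\sqrt{\delta_j}\big),\qquad\partial_\tau\big[\psi(x,N_j)\big]=O\Big(1+\frac{\sqrt{\delta_j}}{\eps_j}\Big),
\]
and
\begin{align*}
\partial_\tau v_j&=\frac1{\eps_j}\langle\partial_\tau\rho,\eta_{j,x}\rangle-\nabla\widetilde G(N_j)\cdot DN_j\tau\\
&=\frac1{\eps_j}\langle\partial_\tau\rho,\eta_{j,x}\rangle-\nabla G_\rho(\nu_j)\cdot A_j\tau+O\Big(\frac{\delta_j}{\eps_j}\Big).
\end{align*}
The first two terms of the last line are $O(\sqrt{\delta_j}/\eps_j)$, and $\psi(x,N_j)=\psi(x,\nu_j)+O(\sqrt{\delta_j})$. Therefore, on $\partial^*E_j\cap B_R$,
\[
\partial_\tau f=\psi(x,\nu_j)\Big(\frac1{\eps_j}\langle\partial_\tau\rho,\eta_{j,x}\rangle-\nabla G_\rho(\nu_j)\cdot A_j\tau\Big)+O\Big(\sqrt{\delta_j}+\frac{\delta_j}{\eps_j}\Big).
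\]
We integrate against $\mu_j$. The first term gives $\ell_j(a)$ with $a(x,\nu,z)=\psi(x,\nu)\,\tau^{ik}(\nu)\cdot\nabla\rho(z)$. Letting $j\to\infty$ and using \eqref{eq:errors}, \eqref{eq:height} and \eqref{eq:gradG}, we find
\[
\int\psi(x,\nu)\int_{\nu^\perp\cap\calO}\big(h\,\partial_\tau\rho+\rho\,z\cdot A\tau\big)\dd\calH^{n-1}(z)\dd V(x,\nu)=0,\qquad\tau=\tau^{ik}(\nu).
\]

\textit{Step 2.} We integrate the second term by parts in $\nu^\perp$, using the symmetry of $A$. Since $\psi$ is arbitrary, for $V$-almost every $(x,\nu)$ we obtain
\[
\int_{\nu^\perp\cap\calO}\Big(h-\frac12Az\cdot z\Big)\partial_\tau\rho\dd\calH^{n-1}(z)=0\qquad\text{for all }\tau\in\nu^\perp .
\]
This holds first for $\rho$ in a countable dense subset of $C_c^\infty(\calO)$, and then for all $\rho$. Every test function on $\nu^\perp\cap\calO$ is the restriction of such a $\rho$, and $\nu^\perp\cap\calO$ is connected by Lemma~\ref{lem:w}. Hence there is a number $c(x,\nu)$ such that
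\[
h(x,\nu,z)=\frac12A(x,\nu)z\cdot z+c(x,\nu)\qquad\text{for almost every }z\in\nu^\perp\cap\calO .
\]

\textit{Step 3.} By \eqref{eq:height}, for $V$-almost every $(x,\nu)$ the function $wh^2$ is integrable on $\nu^\perp\cap\calO$. So is $w\,(Az\cdot z)^2$, by Lemma~\ref{lem:w}. Thus $c(x,\nu)^2w$ is integrable on $\nu^\perp\cap\calO$. But by \eqref{eq:wsing}, $w$ is not integrable near the origin on any hyperplane. We conclude that $c(x,\nu)=0$. Finally, \eqref{eq:height} and \eqref{eq:wmom} give
\[
\Lambda\geq\frac18\int w\,(Az\cdot z)^2\dd\mathfrak m=\int Q_\nu(A)\dd V .\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{main:cpt}. Applied to a constant sequence, the theorem gives a second-order analogue of the Bourgain--Brezis--Mironescu criterion.

\begin{cor}
If $\liminf_{\eps\to0}\calF_\eps(E)<\infty$, then $V_E$ has a second fundamental form $A\in L^2(V_E)$, and $\int Q_\nu(A)\dd V_E\leq\liminf_{\eps\to0}\calF_\eps(E)$.
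\end{cor}

\subsection{\texorpdfstring{$\Gamma$}{Gamma}-convergence to the bending energy}\label{subsec:gamma}

\begin{proof}[Proof of Theorem~\ref{main:gamma}]
Part (ii) is Proposition~\ref{prp:smooth}. For (i), we may assume that the lower limit $\Lambda$ is finite. Let $V$ and $A$ be given by Theorem~\ref{main:cpt}. Since $V$ is integral and bounds $E$,
\[
(\theta^+-\theta^-)\,\mathbf n\,\calH^{n-1}\res M=\nu_E\,\calH^{n-1}\res\partial E .
\]
Thus almost every point of $\partial E$ lies in $M$, and at such a point the orientation $\nu_E$ has multiplicity at least one. In other words, $V\geq V_E$. Apply Lemma~\ref{lem:local} to a $C^1$ extension $\mathbf m$ of $\nu_E$. It gives $A(x,\nu_E(x))=A_E(x)$ for $\calH^{n-1}$-almost every $x\in\partial E$. As $Q_\nu\geq0$, we conclude that
\[
\Lambda\geq\int Q_\nu(A)\dd V\geq\int Q_\nu(A)\dd V_E=\calW(E).\qedhere
\]
\end{proof}

\begin{rmk}\label{rmk:sheets}
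Higher multiplicities do occur in Theorem~\ref{main:cpt}, and \eqref{eq:lower} is sharp for them. Let $E$ be bounded and smooth, and let $\Sigma$ be a closed smooth hypersurface disjoint from $\overline E$. Set $E^t\coloneqq E\cup\{\dist(\cdot,\Sigma)<t\}$. For small fixed $t$ we have $\calF_\eps(E^t)\to\calW(E^t)$ as $\eps\to0$. Letting $t\to0$ slowly enough produces a sequence which converges to $E$. Its limit varifold is $V_E$ plus both orientations of $\Sigma$, and equality holds in \eqref{eq:lower}.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{main:bv}]
By the coarea formulas for the two terms of the functional,
\begin{equation}\label{eq:coarea}
\calF_\eps(v)=\int_\R\calF_\eps(\{v>t\})\dd t\qquad\text{for all }v\in\mathrm{BV}(\R^n).
\end{equation}
Let $Z$ be the set of critical values of $u$. It is compact, contains $0$, and is negligible by Sard's theorem. For $t\notin Z$, the set $\{u>t\}$ has compact smooth boundary, with second fundamental form $-\Pi D^2u\,\Pi/|\nabla u|$. By the coarea formula, the integral in the statement equals $J\coloneqq\int_\R\calW(\{u>t\})\dd t$.

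\textit{Step 1.} Let $\eps_j\to0$ and $u_j\to u$ in $L^1_\loc$. We may assume that $u_j\in\mathrm{BV}(\R^n)$, that $\calF_{\eps_j}(u_j)$ has a limit, and that $u_j\to u$ almost everywhere. Then $\{u_j>t\}\to\{u>t\}$ in $L^1_\loc$ for almost every $t$. By \eqref{eq:coarea}, Fatou's lemma and Theorem~\ref{main:gamma}(i), we get $\lim_j\calF_{\eps_j}(u_j)\geq J$.

\textit{Step 2.} For $k\geq1$, let
\[
S_k\coloneqq\{t:\dist(t,Z)>1/k\},\qquad g_k(s)\coloneqq\int_0^s\ind_{S_k}(t)\dd t,\qquad v_k\coloneqq g_k\circ u .
\]
Since $Z$ is compact and negligible, $v_k\to u$ in $L^1$. A change of variables in \eqref{eq:coarea} gives
\[
\calF_\eps(v_k)=\int_{S_k}\calF_\eps(\{u>t\})\dd t .
\]
On the compact set $u^{-1}(\overline{S_k})$, the function $|\nabla u|$ is bounded away from zero. By Taylor's formula, the sets $\{u>t\}$ with $t\in S_k$ therefore satisfy the interior and exterior ball conditions with a common radius. Their perimeters are integrable in $t$. Proposition~\ref{prp:smooth} and dominated convergence now give
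\[
\lim_{\eps\to0}\calF_\eps(v_k)=\int_{S_k}\calW(\{u>t\})\dd t\leq J .
\]
A diagonal argument provides a family converging to $u$ in $L^1$ along which the upper limit of the energies is at most $J$.
\end{proof}

\begin{proof}[Proof of Application~\ref{main:app}]
For small $\eps$, both terms on the right-hand side of \eqref{eq:window} are nonnegative, so a bound on the energy gives a bound on $\calF_\eps$. The lower bound follows from Theorem~\ref{main:gamma}(i), formula \eqref{eq:Qrad} and the lower semicontinuity of the perimeter. The constant sequence is a recovery sequence by Theorem~\ref{main:gamma}(ii), and it satisfies the volume constraint.

For $K(z)=e^{-|z|}/(2\pi|z|)$ in $\R^3$, we compute
\[
\varphi=\frac12\int_0^\infty r^2e^{-r}\dd r=1,\qquad c_K=\frac1{192}\int_0^\infty r^4e^{-r}\dd r=\frac18 .
\]
Finally $H^2+2|A|^2=3H^2-4\kappa_1\kappa_2$, where $\kappa_1,\kappa_2$ are the principal curvatures, and we apply the Gauss--Bonnet theorem.
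\end{proof}

\appendix

\section{Asymptotics on a fixed smooth set}\label{app:smooth}

\begin{prp}\label{prp:smooth}
Let $E$ be an open set with compact $C^2$ boundary. Let $R>0$ be such that, at each point of $\partial E$, there are an interior and an exterior tangent ball of radius $R$. Then
\[
\calF_\eps(E)\leq CR^{-2}P(E)\quad\text{for all }\eps>0,\qquad\text{and}\qquad\lim_{\eps\to0}\calF_\eps(E)=\calW(E).
\]
\end{prp}

\begin{proof}
Fix $x\in\partial E$, and write $\nu=\nu_E(x)$ and $A=A_E(x)$. If $\eta_x(z)\neq0$, then $x+\eps z$ lies in neither of the two open tangent balls. This means that
\begin{equation}\label{eq:lens}
|z\cdot\nu|\leq\frac{\eps|z|^2}{2R}.
\end{equation}
We use the coordinates
\[
z=r\big(\eps s\,\nu+\sqrt{1-\eps^2s^2}\,\theta\big),\qquad r>0,\quad|s|<1/\eps,\quad\theta\in\bbS^{n-1}\cap\nu^\perp .
\]
In these coordinates, \eqref{eq:eta} reads
\[
\frac{\delta(x)}{\eps^2}=\int_0^\infty\int_{\bbS^{n-1}\cap\nu^\perp}\int_{-1/\eps}^{1/\eps}r^nw(z)\,|s|\,|\eta_x(z)|\,(1-\eps^2s^2)^{\frac{n-3}2}\dd s\dd\calH^{n-2}(\theta)\dd r .
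\]
By \eqref{eq:lens}, the integrand is at most $r^n\bar w(r)|s|\ind_{\{|s|\leq r/(2R)\}}$. This function is integrable by Lemma~\ref{lem:w}, with integral at most $CR^{-2}$. Together with Proposition~\ref{prp:rep}, this proves the uniform bound.

Near $x$, the set $E$ consists of the points $x+y+t\nu$ with $y\in\nu^\perp$ and $t<-\frac12Ay\cdot y+o(|y|^2)$. For the point $x+\eps z$ we have $t=\eps^2rs$ and $y=\eps r\theta+o(\eps)$. Hence, for almost every $(r,\theta,s)$, the quantity $|\eta_x(z)|$ tends to $1$ if $s$ lies between $0$ and $-\frac r2A\theta\cdot\theta$, and to $0$ otherwise. Since $w$ is continuous, dominated convergence and \eqref{eq:wmom} give
\[
\lim_{\eps\to0}\frac{\delta(x)}{\eps^2}=\frac18\int_0^\infty\int_{\bbS^{n-1}\cap\nu^\perp}r^{n+2}w(r\theta)(A\theta\cdot\theta)^2\dd\calH^{n-2}(\theta)\dd r=Q_\nu(A).
\]
We integrate over $\partial E$ and use dominated convergence once more.
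\end{proof}

\end{document}
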